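\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IA}{{\mathbb A}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\interior}{\mathrm{int}\,}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}
\title[Parametrization of a semialgebraic set]
{Polynomial and regular parametrization\\ of a semialgebraic set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
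We determine which semialgebraic subsets of $\IR^n$ with nonempty interior are regular images of a Euclidean space (a problem of Gamboa), and which are polynomial images of a closed ball (a problem of Fernando and Ueno). Apart from compactness in the second case, the only condition is connectedness by analytic paths. The source can be taken to be $\IR^{n+1}$ and the $n$-dimensional ball, respectively, and neither dimension can be lowered in general. We also determine the polynomial images of Euclidean spaces among convex sets and among complements of bounded sets.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
The image of a Euclidean space, or of a closed ball, under a polynomial or regular mapping is semialgebraic. The problem of recognizing these images was raised for Euclidean spaces by Gamboa in 1990 (see \cite{FG1,FG2}), and for balls by Fernando and Ueno \cite{FU3}, following \cite{KPS}. Beyond dimension one \cite{F1}, the answers known to us concern special families of sets, mostly with piecewise linear boundary. We solve the problem for regular images of Euclidean spaces and for polynomial images of balls, for all sets with nonempty interior.

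Our starting point is the idea behind the global smoothing theorem of Bierstone and Parusi\'nski \cite{BP}: when a parametrization is allowed to be many-to-one, a set can be cut into small cells, and each cell can be treated separately by a local construction that folds along its boundary. In \cite{BP}, the source is the disjoint union of the resulting pieces. We show that such pieces, although they need not be rational, can all be placed along hypersurfaces in one cube, in such a way that a single polynomial mapping interpolates them.

\subsection{Images of a closed ball}
A set $S\subset\IR^n$ is \emph{connected by analytic paths} if any two of its points are the endpoints of a path $[0,1]\to S$ that is analytic on a neighbourhood of $[0,1]$. Every analytic image of a convex set has this property. So does every connected open set, but not every connected union of triangles (Example \ref{ex:triangles}). The theorems below are proved in Section \ref{sec:param}.

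\begin{theorem}[Polynomial images of a ball]\label{thm:ball}
Let $S\subset \IR^n$ be a semialgebraic set with nonempty interior. The following are equivalent:
\begin{enumerate}
\item $S$ is the image of the closed unit ball of some $\IR^m$ under a polynomial mapping;
\item $S$ is the image of the closed unit ball of $\IR^n$ under a polynomial mapping;
\item $S$ is compact and connected by analytic paths.
\end{enumerate}
\end{theorem}

Fernando and Ueno \cite{FU3} proved this for finite unions of $n$-dimensional convex polytopes. They also treated, with $m=n+1$, finite unions of ``bricks'', which are special sets already known to be polynomial images of a ball. The analogue of Theorem \ref{thm:ball} for Nash mappings is due to Carbone and Fernando \cite{CF}.

\subsection{Images of a Euclidean space}
A mapping $\IR^m\to\IR^n$ is \emph{regular} if its components are quotients of polynomials with nowhere vanishing denominators. An irreducible variety $V$ over $\IR$ is \emph{retract rational} if the identity mapping of some nonempty Zariski-open subset of $V$ factors through a Zariski-open subset of a projective space, by morphisms defined over $\IR$. Rational varieties are retract rational.

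\begin{theorem}[Regular images]\label{thm:reg}
Let $S\subset\IR^n$ be a semialgebraic set of dimension $d\geq1$ whose Zariski closure is retract rational; for example, any semialgebraic set with nonempty interior. The following are equivalent:
\begin{enumerate}
\item $S$ is the image of some $\IR^m$ under a regular mapping;
\item $S$ is the image of $\IR^{d+1}$ under a regular mapping;
\item $S$ is connected by analytic paths.
\end{enumerate}
\end{theorem}

The set $S$ need not be bounded or locally closed. Theorem \ref{thm:reg} is the counterpart for regular mappings of Fernando's solution of Shiota's conjecture \cite{F2}, according to which a $d$-dimensional semialgebraic set is a Nash image of $\IR^d$ if and only if it is connected by analytic paths. For regular mappings, the extra dimension is needed (Example \ref{ex:fermat}), and so is some hypothesis on the Zariski closure (Example \ref{ex:curves}). Convex polyhedra, their interiors and their complements were treated in \cite{FGU1,FU1}, with source $\IR^d$.

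Polynomial images of $\IR^m$ satisfy further conditions at infinity \cite{FU2}. We characterize them within two classes of sets, for which the polyhedral cases are in \cite{FU1,FGU2}.

\begin{theorem}[Polynomial images]\label{thm:poly}
Let $S\subset\IR^n$ be a nonempty semialgebraic set.
\begin{enumerate}
\item Suppose that $n\geq2$ and $\IR^n\setminus S$ is bounded. Then $S$ is a polynomial image of some $\IR^m$ if and only if it is connected by analytic paths. In this case, one can take $m=n+1$.
\item Suppose that $S$ is convex. Then $S$ is a polynomial image of some $\IR^m$ if and only if every linear function is either constant or unbounded on $S$. In this case, one can take $m=\dim S+2$.
\end{enumerate}
\end{theorem}

We do not characterize polynomial images of $\IR^m$ in general, nor regular images whose Zariski closure is unirational but not retract rational.

\begin{remark}
Besides the folding of cells from \cite{BP}, we borrow from \cite{F2,FU3,CF} the ideas of joining pieces by analytic ``bridges'', of arranging them along a time coordinate, and of approximating with prescribed jets. The main new step is the combination of Lemmas \ref{lem:interp} and \ref{lem:chart}, which turns algebraic jets into polynomial ones without raising the dimension of the source. It is in the spirit of the Artin--Mazur description of Nash functions \cite[\S8.4]{BCR}, and of Jelonek's theorem that a smooth variety is locally a closed affine hypersurface \cite{J1}.
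\end{remark}

\section{Parametrization theorems}\label{sec:param}
We write $I=[0,1]$. A mapping is called analytic on a compact set if it is analytic in a neighbourhood. We use {\L}ojasiewicz's inequality in the following form \cite[Thm.\,6.4]{BM}: if $f,g$ are continuous subanalytic functions on a compact subanalytic set and $f^{-1}(0)\subset g^{-1}(0)$, then $|f|\geq c|g|^N$, for some $c,N>0$.

\subsection{Interpolation along graphs}\label{subsec:interp}
Given a compact cube $Q\subset\IR^k$, let $\cR(Q)$ denote the ring of quotients of polynomials with denominators that have no zero on $Q$. An element without zeros on $Q$ is a unit. By an \emph{\'etale algebra} on $Q$, we mean a ring of functions $\cR(Q)[\theta]$, where $\theta:Q\to\IR$ is a continuous root of a monic polynomial $p\in\cR(Q)[T]$ whose discriminant has no zero on $Q$.

The elements of an \'etale algebra are analytic. The algebra is closed under partial derivatives, because $p'(\theta)$ is invertible in it. Its pull-back by a polynomial mapping of cubes $Q'\to Q$ lies in an \'etale algebra on $Q'$.

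\begin{lemma}\label{lem:interp}
Let $c_{j\nu}:I^k\to\IR^n$, $1\leq j\leq r$, $0\leq\nu<N$, be mappings. Assume that, for each $j$, the components of all $c_{j\nu}$ lie in one \'etale algebra. Then there are a polynomial $h(u,w)$, analytic functions $g_j$ on $I^k$ with $|g_j-4j|<1/2$, and a polynomial mapping $P_0:\IR^{k+1}\to\IR^n$, such that:
\begin{enumerate}
\item for $u\in I^k$, the zeros of $h(u,\cdot)$ in $[1,\infty)$ are $g_1(u),\ldots,g_r(u)$, and they are simple; moreover, $\inf |h|>0$ on $I^k\times[4r+1,\infty)$;
\item $\partial_w^\nu P_0(u,g_j(u))=c_{j\nu}(u)$, for all $j,\nu$ and $u\in I^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cR=\cR(I^k)$, and let $\cR[\theta_j]$ be the given algebras, with defining polynomials $p_j$. Set
\[
B=\prod_{j=1}^r\cR[T]/(p_j),
\]
a free $\cR$-module of rank $m$, say. Since $I^k$ is simply connected, the complex roots of $p_1,\ldots,p_r$ form $m$ continuous functions on $I^k$, which we call the \emph{sheets}. Complex conjugation permutes the sheets of each $p_j$. An element of $B$ has a value on each sheet, which is a continuous function on $I^k$. Choose $c_\nu\in B^n$ with value $c_{j\nu}$ on the sheet $\theta_j$, for all $j$.

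Assign the number $1/(4j)$ to the sheet $\theta_j$. Assign distinct complex numbers of modulus $>2$ to the other sheets, compatibly with conjugation. By Lagrange interpolation, the numbers assigned to the sheets of $p_j$ are the values of a polynomial in $T$ with continuous real coefficients. Approximating these coefficients by polynomials in $u$, we get $\zeta\in B$ whose values $\zeta_1,\ldots,\zeta_m$ are as close as we wish to the assigned numbers. In particular, we can assume that they are distinct and nonzero at every point of $I^k$.

The determinant of $1,\zeta,\ldots,\zeta^{m-1}$ with respect to a basis of $B$ then has no zero on $I^k$, so that $B=\cR[\zeta]$. Let $p\in\cR[T]$ be the characteristic polynomial of $\zeta$. The elements $\zeta$ and $p'(\zeta)$ are units of $B$, because their norms have no zero on $I^k$. Choose a polynomial $\beta(u)$ without zeros on $I^k$, such that $\beta p$ has polynomial coefficients, and such that $1/\zeta$, $1/p'(\zeta)$ and the components of all $c_\nu$ belong to
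\[
B_0:=\IR[u,1/\beta][\zeta]\subset B.
\]
After multiplying $\beta$ by a polynomial approximation of $1/\beta$, we can assume that $\beta$ is as close to $1$ as we wish on $I^k$. Define
\[
\om:=\frac1{\beta^2\zeta}\in B_0,\qquad
h(u,w):=(\beta^2w)^m\,p\Big(\frac1{\beta^2w}\Big)=\prod_{i=1}^m(1-\beta^2\zeta_iw).
\]
The zeros of $h(u,\cdot)$ are the values of $\om$. Let $g_j$ be its value on $\theta_j$. If the approximations are close enough, then $|g_j-4j|<1/2$, and the other values of $\om$ have modulus $<1$. The product formula now gives (1).

Since $p$ is monic and $\beta p$ has polynomial coefficients, $h=1+\beta w\,h_1(u,w)$, where $h_1$ is a polynomial. From $h(u,\om)=0$, we get $1/(\beta\om)\in\IR[u,\om]$. Thus $\IR[u,\om]$ contains $1/\beta$, $1/\om$ and $\zeta$; i.e.,
\[
B_0=\IR[u,\om].
\]
Moreover, $\partial_wh(u,\om)=-(\beta^2\om)^mp'(\zeta)/(\beta^2\om^2)$ is a unit of $B_0$.

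Suppose that a polynomial mapping $P_0$ satisfies $\partial_w^\mu P_0(u,\om)=c_\mu$, for all $\mu<\nu$. Adding $h^\nu R$ to $P_0$, where $R$ is a polynomial mapping, preserves these equations and adds $\nu!\,\partial_wh(u,\om)^\nu R(u,\om)$ to $\partial_w^\nu P_0(u,\om)$. The latter increment is an arbitrary element of $B_0^n$. By induction, we can solve the equations for all $\nu<N$. Evaluation on $\theta_j$ gives (2).
\end{proof}

\subsection{Gluing of strips}\label{subsec:glue}
Let $\Om\subset\IR^n$ be an open semialgebraic set. A \emph{strip} in $\Om$ is an analytic mapping $F:I^k\times[-1,1]\to\IR^n$ such that:
\begin{itemize}
\item[(a)] $F(u,\tau)\in\Om$ whenever $\tau\neq0$;
\item[(b)] the components of all derivatives $\partial_\tau^\nu F(\cdot,0)$ lie in one \'etale algebra on $I^k$.
\end{itemize}
A sequence of strips $F_1,\ldots,F_r$ (with the same $k$) is a \emph{chain} if $F_j(\cdot,1)$ and $F_{j+1}(\cdot,-1)$ take values in the same connected component of $\Om$, for all $j<r$.

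\begin{lemma}\label{lem:glue}
Let $F_1,\ldots,F_r$ be a chain in $\Om$, and let $J=[2,4r+3]$. For every large enough integer $N$, there are $h,g_1,\ldots,g_r$ as in Lemma \ref{lem:interp}(1), a continuous mapping $F:I^k\times J\to\IR^n$ and $c>0$, such that:
\begin{enumerate}
\item $F(u,g_j(u)+\tau)=F_j(u,\tau)$ for $|\tau|\leq1$; also, $F(u,2)=F_1(u,-1)$, and $F(u,w)=F_r(u,1)$ for $w\geq4r+2$;
\item $\dist(F,\IR^n\setminus\Om)\geq c|h|^N$ on $I^k\times J$;
\item for every $\ep>0$, there is a polynomial mapping $P$ with $|P-F|\leq\ep|h|^N$ on $I^k\times J$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (a) and {\L}ojasiewicz's inequality, $\dist(F_j,\IR^n\setminus\Om)\geq c'|\tau|^N$ for all $j$, if $N$ is large enough. Apply Lemma \ref{lem:interp} to $c_{j\nu}=\partial_\tau^\nu F_j(\cdot,0)$, $\nu<N$. The slabs $\{|w-g_j(u)|\leq1\}$ are disjoint, and we define $F$ on them by (1). On the $j$th slab, $h$ is the product of $\tau=w-g_j(u)$ and a nowhere vanishing analytic function.

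Since $I^k$ is contractible, $F_j(\cdot,1)$ and $F_{j+1}(\cdot,-1)$ are homotopic in $\Om$. We use such a homotopy to define $F$ between consecutive slabs. Below the first slab and above the last, we take $F$ independent of $w$. Then (2) holds on the slabs by the choice of $N$, and elsewhere by compactness.

On each slab, $F-P_0$ is analytic and divisible by $\tau^N$. Hence $(F-P_0)/h^N$ extends continuously to $I^k\times J$. Approximate it within $\ep$ by a polynomial mapping $R$, and set $P=P_0+h^NR$.
\end{proof}

If $\ep<c$, then $P$ maps every point of $I^k\times J$ outside the graphs of the $g_j$ into $\Om$. Furthermore, the analytic mappings $P_j(u,\tau):=P(u,g_j(u)+\tau)$ satisfy
\begin{equation}\label{eq:close}
|P_j(u,\tau)-F_j(u,\tau)|\leq C\ep|\tau|^N\quad\text{on } I^k\times[-1,1],
\end{equation}
where $C$ does not depend on $\ep$.

\subsection{Covering by cells}\label{subsec:cells}
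Let $S\subset\IR^n$ be a semialgebraic set of dimension $d\geq 1$, whose Zariski closure $V\subset\IA^n$ is irreducible. There are finitely many polynomials $s_\alpha$, none identically zero on $V$, whose signs determine whether a point of $V(\IR)$ belongs to $S$.

By resolution of singularities \cite{H}, there are a smooth projective variety $Y$ over $\IR$, a birational morphism $\pi$ from $Y$ to the closure of $V$ in $\IP^n$, and a simple normal crossings divisor $D\subset Y$, such that $\pi$ embeds $Y\setminus D$ as an open subset of $V$ on which no $s_\alpha$ vanishes. We can also arrange that this open subset avoids a given proper closed subset of $V$, and that a given rational mapping from $V$ to a projective space becomes a morphism on $Y$. Set
\[
W:=\{y\in Y(\IR)\setminus D:\ \pi(y)\in S\}.
\]
Then $W$ is a union of connected components of $Y(\IR)\setminus D$. It is nonempty, since $S$ is Zariski dense in $V$.

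\begin{lemma}\label{lem:chart}
Let $y\in Y(\IR)$, and let $f$ be a finite tuple of rational functions on $Y$, regular at $y$ and on $Y\setminus D$. Then there is an analytic embedding $\ka:[-1,1]^d\to Y(\IR)$, with $\ka(0)=y$, such that:
\begin{enumerate}
\item every component of $D$ that meets the image of $\ka$ has one of the coordinates $v_1,\ldots,v_d$ as a local equation there;
\item the components of $f\circ\ka$ lie in one \'etale algebra on $[-1,1]^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_1,\ldots,D_e$ be the components of $D$ through $y$. Put $D_i=0$ for $i=0$ and for $e<i\leq d$. Take a divisor $L$ such that every $L-D_i$ is very ample. Choose successively general real members $H_i\in|L-D_i|$, $i=0,\ldots,d$, subject to the condition that $y\in H_i$ if $i>e$.

The divisor $D+H_0+\cdots+H_d$ is reduced and has simple normal crossings. Away from $y$, this is Bertini's theorem, because the linear systems have no other base point. At $y$, it holds because $H_0,\ldots,H_e$ miss $y$, while $H_{e+1},\ldots,H_d$ have general tangent hyperplanes.

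Let $\sigma_i$ be a real section of $\cO_Y(L)$ with divisor $D_i+H_i$, and let $Z=\{\sigma_1=\cdots=\sigma_d=0\}$; then $y\in Z$. At most $d$ components of a normal crossings divisor pass through any point. So a complex point of $Z$ lies on exactly one component of each $D_i+H_i$, $1\leq i\leq d$, and on no other component. At such a point, therefore, $\sigma_0\neq0$, the functions $v_i=\sigma_i/\sigma_0$ are local coordinates, and $f$ is regular (its poles are components of $D$ other than $D_1,\ldots,D_e$).

It follows that $[\sigma_0:\cdots:\sigma_d]$ is a morphism $Y\to\IP^d$. It is finite because $L$ is ample, and it is \'etale at every point over the origin of $\IA^d$. Let $\cO$ be the local ring of $\IA^d$ at the origin. The semilocal ring $B$ of $Y$ along $Z$ is a finite \'etale $\cO$-algebra containing the components of $f$. Its closed fibre is a product of copies of $\IR$ and $\IC$, so is generated by one element. By Nakayama's lemma, $B\cong\cO[T]/(p)$, where $p$ is monic and its discriminant is a unit. We obtain $\ka$ by restricting the local inverse of $(v_1,\ldots,v_d)$ at $y$ to a small enough cube, and rescaling.
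\end{proof}

Properties (1) and (2) are preserved by permutations and sign changes of the coordinates. We call a chart $\ka$ with these properties a \emph{cell} if $\ka((0,1]^d)\subset W$.

Let $K$ be a compact subset of $\overline W$, and suppose that a tuple $f$ as in Lemma \ref{lem:chart} is given for every $y\in K$. Cover $K$ by finitely many sets $\ka((-1/8,1/8)^d)$. Each open orthant of a chart is connected and misses $D$, so it lies either in $W$ or in its complement. Every point of $K$ is in the closure of an orthant of the first kind. Therefore, there is a finite family of cells, closed under permutation of the coordinates, such that
\begin{equation}\label{eq:cover}
K\subset\bigcup_\ka\ka([0,1/8]^d).
\end{equation}

A \emph{fold} is a mapping $G=\ka\circ\la$, where $\ka$ is a cell and $\la:I^k\times[-1,1]\to[0,1]^d$ is a polynomial mapping, even in $\tau$, such that $\la(u,\tau)\in(0,1]^d$ when $\tau\neq0$. Thus $G(u,\tau)\in W$ when $\tau\neq0$. By the chain rule and the properties of \'etale algebras, $f\circ G$ satisfies condition (b) of \S\ref{subsec:glue}.

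For $A\subset\{1,\ldots,d\}$, define $\la^A:I^d\times[-1,1]\to[0,1]^d$ by
\begin{equation}\label{eq:face}
\la^A_i=\tau^2/2\quad(i\in A),\qquad \la^A_i=(u_i+\tau^2)/2\quad(i\notin A).
\end{equation}
The faces $C_A:=\la^A((0,1)^d\times\{0\})$ partition $[0,1/2)^d$. We call $\ka\circ\la^A$ an \emph{$S$-fold} if $\pi(\ka(C_A))\subset S$.

\begin{lemma}\label{lem:face}
Every point of $S\cap\pi(K)$ equals $\pi(G(u,0))$, for some $u\in(0,1)^d$ and some $S$-fold $G$ of a cell in \eqref{eq:cover}.
\end{lemma}

\begin{proof}
The point has the form $\pi(\ka(v))$, where $v$ belongs to some face $C_A$. The inverse image under $\pi$ of the hyperplane at infinity is a union of components of $D$. It misses $\ka(v)$, and therefore all of $\ka(C_A)$. The zeros and poles of $s_\alpha\circ\pi$ lie in $D$, so that $s_\alpha\circ\pi\circ\ka$ is a Laurent monomial times a nowhere vanishing analytic function. Hence it has constant sign on $C_A$, and $\pi(\ka(C_A))\subset S$.
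\end{proof}

\subsection{Bridges}
A \emph{bridge} is an analytic mapping $G:I^k\times[-1,1]\to Y(\IR)$, independent of $u\in I^k$, such that $G(u,\tau)\in W$ when $\tau\neq0$, and $\pi(G(u,0))\in S$. A bridge can be reversed or shortened by a linear change of $\tau$. An analytic mapping that is independent of $u$ satisfies condition (b) trivially.

\begin{lemma}\label{lem:bridge}
Assume that $S$ is connected by analytic paths. Then:
\begin{enumerate}
\item $S\subset\pi(\overline W)$.
\item Any finite set of folds (with the same $k$) can be arranged, by inserting bridges, in a sequence $G_1,\ldots,G_r$ such that $G_j(\cdot,1)$ and $G_{j+1}(\cdot,-1)$ take values in the same component of $W$, for all $j<r$. The component containing the values of $G_r(\cdot,1)$ can be prescribed.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be an analytic path in $S$ starting at a point of $\pi(W)$. The complement of $\pi(Y\setminus D)$ in $V$ is algebraic, so $\gamma(t)\in\pi(W)$ for all but finitely many $t$. The lifting of $\gamma$ to $W$ has meromorphic homogeneous coordinates. It therefore extends to an analytic path $\tilde\gamma$ in $Y(\IR)$, with $\pi\circ\tilde\gamma=\gamma$. This gives (1).

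If $\gamma$ also ends in $\pi(W)$, then the restrictions of $\tilde\gamma$ to small intervals around the exceptional values of $t$ are bridges. So any two components of $W$ are joined by a finite sequence of bridges. A fold begins and ends in the same component, and (2) follows.
\end{proof}

\subsection{Proofs of the main theorems}
We will use the following fact from \cite{FG1}. The polynomial mapping
\[
(z,t)\mapsto\big((zt-1)^2+z^2,\ t(zt-1)\big)
\]
sends $\IR^2$ onto $(0,\infty)\times\IR$. Applying it successively to the pairs $(z_i,t)$, we see that
\begin{equation}\label{eq:orthant}
(0,\infty)^k\times\IR\ \text{ is a polynomial image of }\ \IR^{k+1}.
\end{equation}
Composing with $z_i\mapsto z_i/(1+z_i)$ and $t\mapsto 2t/(1+t^2)$, we see also that $(0,1)^k\times J$ is a regular image of $\IR^{k+1}$, for every compact interval $J$.

The necessity of the conditions in the three theorems is clear: the image of a segment is an analytic path, and a nonconstant polynomial on $\IR^m$ is unbounded. We prove their sufficiency.

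\begin{proof}[Proof of Theorem \ref{thm:ball}]
Let $S$ be compact and connected by analytic paths. We use \S\ref{subsec:cells} with $V=\IA^n$. Then $\pi$ is a local diffeomorphism from $W$ into $\Om:=\interior S$, and $S=\pi(\overline W)$. Choose cells as in \eqref{eq:cover}, with $K=\overline W$ and $f=\pi$. For each cell $\ka$, consider the fold $\ka\circ\la$, where $k=n-1$ and
\[
\la(u,\tau)=\tfrac12\,(u_1+\tau^4,\ldots,u_{n-1}+\tau^4,\ \tau^2).
\]
Arrange these folds as in Lemma \ref{lem:bridge}. The mappings $F_j=\pi\circ G_j$ form a chain in $\Om$.

If $G_j$ is a fold, then $\det DF_j\neq0$ where $\tau\neq0$. So there are $C_1$ and an integer $M\geq0$ such that $\|DF_j^{-1}\|\leq C_1|\tau|^{-M}$, for all folds. Apply Lemma \ref{lem:glue}, with $N\geq2M+2$ and $\ep<c$. Then $P(I^{n-1}\times J)\subset\overline\Om\subset S$. We will show that equality holds if $\ep$ is small enough.

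Since $P(I^{n-1}\times J)$ is compact, it is enough to show that it contains the points $\pi(\ka(v))$ with $0<v_n\leq v_i\leq1/8$ for all $i$; these are dense in $S$, by \eqref{eq:cover}. Such a point equals $F_j(z_0)$, where $G_j=\ka\circ\la$ and $z_0=(u,\tau_0)$ satisfies
\[
0<\tau_0=\sqrt{2v_n}\leq\tfrac12,\qquad \tfrac12\tau_0^2\leq u_i=2v_i-\tau_0^4\leq\tfrac14.
\]
Let $0<\eta\leq1/2$. The closed ball $E$ with centre $z_0$ and radius $\rho=\eta\tau_0^{M+2}$ lies in $I^{n-1}\times[0,2\tau_0]$. On $E$, set
\[
\Xi(z)=z-DF_j(z_0)^{-1}\big(P_j(z)-F_j(z_0)\big).
\]
By Taylor's formula and \eqref{eq:close},
\[
|\Xi(z)-z_0|\leq C_1\tau_0^{-M}\big(C_2\rho^2+C\ep(2\tau_0)^N\big),
\]
where $C_2$ bounds the second derivatives of the $F_j$. Choose $\eta$ so that $C_1C_2\eta\leq1/2$, and then $\ep$ so that $2^NC_1C\ep\leq\eta/2$. These choices do not depend on $z_0$, and they give $\Xi(E)\subset E$. By Brouwer's theorem, $\Xi$ has a fixed point $z$; i.e., $P_j(z)=F_j(z_0)$.

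Thus $S$ is a polynomial image of an $n$-dimensional cube. Finally, a Chebyshev polynomial of large degree maps both $[-1,1]$ and $[-1/\sqrt n,1/\sqrt n]$ onto $[-1,1]$. Applied to each coordinate, it maps the closed unit ball onto $[-1,1]^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $S$ be connected by analytic paths. By hypothesis, there are nonempty Zariski-open sets $V_0\subset V$ and $U\subset\IP^l$, and morphisms $\iota:V_0\to U$ and $\psi:U\to V_0$, with $\psi\circ\iota=\mathrm{id}$. Choose a real form $b(x_0,\ldots,x_l)$ of positive degree that vanishes on $\IP^l\setminus U$ but not identically on $\iota(V_0)$. After replacing $b$ by a power, we have $\psi=a/b$ on $\{b\neq0\}$, where $a$ is an $n$-tuple of forms of the same degree as $b$. Define
\[
\Om:=\{x\in\IR^{l+1}:\ b(x)\neq0,\ s_\alpha(\psi(x))\neq0\text{ for all }\alpha,\ \psi(x)\in S\}.
\]
This is an open semialgebraic set, invariant under multiplication by nonzero scalars.

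Choose $Y$ and $D$ so that $\iota$ becomes a morphism $Y\to\IP^l$, and so that $b\circ\iota$, as well as every $x_i\circ\iota$ that is not identically zero, vanishes only in $D$. For each $y\in K:=\overline W$, choose $i$ with $x_i(\iota(y))\neq0$, and let
\[
f=(x_0/x_i,\ldots,x_l/x_i)\circ\iota.
\]
Then $f(W)\subset\Om$, and $\psi\circ f=\pi$ on $W$. Take cells as in \eqref{eq:cover}, and arrange all their $S$-folds in a sequence $G_1,\ldots,G_r$, as in Lemma \ref{lem:bridge}. After shortening, each bridge also lies in the domain of one of the tuples $f$.

Set $F_j=\pm f\circ G_j$, using the tuple $f$ attached to $G_j$. These are strips in $\Om$. If $W'$ is a component of $W$, then the inverse image of $\iota(W')$ in $\IR^{l+1}\setminus\{0\}$ lies in $\Om$, and either is connected or has two components exchanged by $x\mapsto-x$. So the signs can be chosen successively to make $F_1,\ldots,F_r$ a chain.

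For each $j$, there is an integer $\mu_j\geq0$ such that, near every point of $(0,1)^d\times\{0\}$,
\begin{equation}\label{eq:unit}
b\circ F_j=\tau^{\mu_j}\cdot(\text{analytic unit}),\qquad a\circ F_j=(b\circ F_j)\cdot(\pi\circ G_j),
\end{equation}
and $\pi\circ G_j$ is analytic with values in $\IR^n$. This is clear for a bridge. For a fold, $b\circ f\circ\ka$ is a monomial times a unit, and each component of \eqref{eq:face} either equals $\tau^2/2$ or is nonzero at the point in question.

Apply Lemma \ref{lem:glue} with $N>\max\mu_j$ and $\ep<c$, and consider the rational mapping $\Phi=(a\circ P)/(b\circ P)$ on $(0,1)^d\times J$. Outside the graphs of the $g_j$, $P$ takes values in $\Om$, so $\Phi$ is analytic with values in $S$. By \eqref{eq:close}, $P_j-F_j$ is divisible by $\tau^N$. By \eqref{eq:unit}, near a point of the $j$th graph,
\[
b\circ P_j=(b\circ F_j)(1+\tau\phi_1),\qquad a\circ P_j=(b\circ F_j)(\pi\circ G_j+\tau\phi_2),
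\]
where $\phi_1,\phi_2$ are analytic. Hence $\Phi$ extends analytically across the graph, and $\Phi(u,g_j(u))=\pi(G_j(u,0))\in S$. These values exhaust $S$, by Lemmas \ref{lem:face} and \ref{lem:bridge}(1).

A rational function that is analytic at a point is regular there, since the ring of convergent power series is faithfully flat over the algebraic local ring. Compose $\Phi$ with a regular surjection $\IR^{d+1}\to(0,1)^d\times J$. The composite has image $S$ and is regular at every point, hence regular \cite[Prop.\,3.2.3]{BCR}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
\emph{I. Sets with bounded complement.} Let $S$ be connected by analytic paths. After rescaling, $\{|x|\geq1\}\subset S$. Set $\Om=\interior S$. We will construct a family of polynomial half-curves that start at one point and sweep out $S$.

Choose closed $(n-1)$-dimensional balls $E_+$, $E_-$ in the slices $u_n=1/3$, $u_n=2/3$ of $(0,1)^n$. Since $n\geq2$, the unit sphere of $\IR^n$ is connected. So there is a continuous mapping $\Theta$ from $I^n$ to this sphere that takes $E_\pm$ homeomorphically onto the set of unit vectors at distance $\geq1/4$ from $(0,\ldots,0,\pm1)$. Let $\Theta_1$ be a polynomial mapping with $|\Theta_1-\Theta|\leq1/20$ on $I^n$.

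Use \S\ref{subsec:cells} with $V=\IA^n$, $f=\pi$ and $K=\overline W\cap\pi^{-1}(\{|x|\leq6\})$. Arrange the $S$-folds as in Lemma \ref{lem:bridge}, ending in a component of $W$ whose image meets $\{|x|>1\}$. Compose with $\pi$, and add a constant strip at the beginning and the strip $4\Theta_1(u)$ at the end. We get a chain $F_1,\ldots,F_r$ in $\Om$, with $F_1\equiv y_0$ and $F_r=4\Theta_1$. The points $F_j(u,0)$, $u\in(0,1)^n$, lie in $S$, and they include all points of $S\cap\{|x|\leq6\}$.

Apply Lemma \ref{lem:glue}, with $N$ even. Write $w_1=4r+2$, $w_2=4r+3$, and define
\begin{align*}
\Ga_0(u,w)&=P(u,w)+\frac{h(u,w)^N}{h(u,2)^N}\,\big(y_0-P(u,2)\big),\\
\Ga(u,w)&=\Ga_0(u,w)+h(u,w)^N\chi(w)\,\Theta_1(u),\qquad \chi(w)=(w-2)\Big(\frac{2w}{w_1+w_2}\Big)^L.
\end{align*}
Then $\Ga$ is a polynomial in $w$ with coefficients in $\cR(I^n)^n$, $\Ga(u,2)=y_0$, and $|\Ga_0-F|\leq2\ep h^N$ on $I^n\times J$. Fix $\ep<c/3$ so small that $2\ep h^N\leq1/5$ on $I^n\times J$. We claim that, for $L$ large,
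\begin{equation}\label{eq:sweep}
\Ga\big((0,1)^n\times[2,\infty)\big)=S.
\end{equation}

As $L\to\infty$, $\chi\to0$ uniformly on $[2,w_1]$. So, for $L$ large, $|\Ga-F|\leq3\ep h^N$ on $I^n\times[2,w_1]$. By Lemma \ref{lem:glue}(1),(2), the image of $(0,1)^n\times[2,w_1]$ lies in $S$ and contains $S\cap\{|x|\leq6\}$.

For $w\geq w_1$, put $\rho=4+h^N\chi\geq4$, so that $\Ga-\rho\Theta_1=\Ga_0-4\Theta_1$. On $[w_1,w_2]$, the latter has norm $\leq1/5\leq\rho/20$. On $[w_2,\infty)$, it is bounded by a fixed polynomial in $w$, while $h^N$ has a positive lower bound; hence its norm is again $\leq\rho/20$, for $L$ large. Therefore,
\begin{equation}\label{eq:tail}
|\Ga-\rho\,\Theta|\leq\rho/10\quad\text{on } I^n\times[w_1,\infty).
\end{equation}
In particular, $|\Ga|>1$ there, so $\Ga$ takes values in $S$. We can also assume that $\rho(u,w_1)\leq5$; and $\rho\to\infty$ uniformly as $w\to\infty$.

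Let $|x|\geq6$. For one of the balls $E=E_\pm$, the direction $x/|x|$ lies in $\Theta(E)$, at distance $\geq3/4$ from $\Theta(\partial E)$. Choose $w_3$ so that $\rho(\cdot,w_3)\geq2|x|$. Let $\rho_0(w)$ be the affine function with values $4$ at $w_1$ and $2|x|$ at $w_3$. By \eqref{eq:tail}, the linear homotopies from $\Ga$ to $\rho\Theta$, and from $\rho\Theta$ to $\rho_0\Theta$, avoid $x$ on the boundary of $E\times[w_1,w_3]$. The mapping $\rho_0\Theta$ is a homeomorphism of this cylinder onto a neighbourhood of $x$. So $\Ga$ has degree $\pm1$ at $x$, and attains the value $x$. This proves \eqref{eq:sweep}.

Now substitute $u_i=z_i/(1+z_i)$. Then $\Ga=y_0+\sum_{\nu\geq1}a_\nu(z)(w-2)^\nu/q(z)$, where $a_\nu$ and $q$ are polynomial, and $q>0$ on $(0,\infty)^n$. The further substitution $w=2+q(z)t^2$ gives a polynomial mapping of $(z,t)$ that takes $(0,\infty)^n\times\IR$ onto $S$. We conclude by \eqref{eq:orthant}.

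\medskip\noindent
\emph{II. Convex sets.} We can assume that $0\in S$, that $S$ spans $\IR^d$, $d\geq1$, and that no nonzero linear function is bounded on $S$. The symmetric convex set $S-S$ then lies in no half-space, so it equals $\IR^d$. Thus $S$ contains arbitrarily long segments parallel to each coordinate axis. By taking averages, we see that $S$ contains arbitrarily large cubes.

By semialgebraic choice and Puiseux expansion at infinity, there is a curve $\gamma_0(T)$, given for large $T$ by a Laurent series in $1/T$ with finitely many positive powers of $T$, such that $S$ contains the ball of radius $T^3$ about $\gamma_0(T)$. Write the sum of the terms of positive degree as $T\gamma(T)$, where $\gamma$ is polynomial. For $T\geq T_0\geq1$, say, $S$ contains the closed ball of radius $T^2$ about $T\gamma(T)$. Since $S$ is convex and contains $0$,
\begin{equation}\label{eq:balls}
|x-s\gamma(T)|\leq sT\ \Longrightarrow\ x\in S\qquad(0<s\leq T,\ T\geq T_0).
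\end{equation}

By Theorem \ref{thm:reg}, $S$ is the image of a regular mapping $\Phi=a/q:\IR^{d+1}\to\IR^d$. Choose a polynomial $R(z)\geq|\Phi(z)|$, and define
\[
s=(1-tq(z))^2,\qquad T=T_0+s+R(z),\qquad P(z,t)=(1-s)\Phi(z)+s\gamma(T).
\]
The mapping $P$ is polynomial, because $(1-s)\Phi=t(2-tq)a$. Its image contains $S$, because $P(z,1/q(z))=\Phi(z)$. If $s\leq1$, then $P$ is a convex combination of $\Phi(z)$ and $\gamma(T)$, both of which lie in $S$. If $s\geq1$, then $|(1-s)\Phi|\leq sT$, and $P\in S$ by \eqref{eq:balls}. Hence $P(\IR^{d+2})=S$.
\end{proof}

\section{Examples}\label{sec:ex}
The examples below concern the hypotheses of the theorems and the dimension of the source.

\begin{example}\label{ex:triangles}
Let $T_a=\{0\leq x\leq1,\ ax\leq y\leq(a+1)x\}\subset\IR^2$. The triangles $T_1$ and $T_3$ meet only at the origin. The two half-branches of a nonconstant analytic arc through the origin have the same tangent line, so no analytic path in $T_1\cup T_3$ passes from one triangle to the other. Thus $T_1\cup T_3$ is not a polynomial image of a ball. On the other hand, $T_1\cup(-T_1)$ is star-shaped and symmetric, and any two of its points are joined by an analytic path through the origin; it is a polynomial image of the closed disc, as was known from \cite{FU3}. By Theorem \ref{thm:ball}, so is the closure of any bounded connected open semialgebraic subset of $\IR^2$ with smooth boundary, whatever the genus of the boundary.
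\end{example}

\begin{example}\label{ex:fermat}
The dimension $d+1$ in Theorem \ref{thm:reg}, and the dimension $n+1$ in Theorem \ref{thm:poly}(1), cannot be lowered in general. The obstruction is of the kind found in \cite{J2,FG2}.

For $n=1$, a bounded regular function on $\IR$ has equal limits at $\pm\infty$, so it attains its supremum or its infimum. Hence $(-1,1)$ is not a regular image of $\IR$.

For $n\geq2$, let $\Sigma=\{x_1^{2e}+\cdots+x_n^{2e}=1\}$, where $2e\geq n+1$, and let $S$ be either component of $\IR^n\setminus\Sigma$. Suppose that $S$ is the image of a regular mapping $\Phi:\IR^n\to\IR^n$. Resolve the indeterminacy of $\Phi:\IP^n\dashrightarrow\IP^n$ by blowings-up with smooth centres lying over the indeterminacy locus. We get a morphism $X\to\IP^n$. Since $X(\IR)$ is compact, its image contains $\Sigma$. The real points mapping to $\Sigma$ lie on the exceptional divisors or on the strict transform of the hyperplane at infinity. Over $\IC$, all these divisors are ruled varieties of dimension $n-1$, and one of them must dominate the projective Fermat hypersurface of degree $2e$. This is impossible, because that hypersurface carries a nonzero holomorphic $(n-1)$-form.
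\end{example}

\begin{example}\label{ex:curves}
An oval of a smooth plane cubic is compact and connected by analytic paths. It is not a regular image of any $\IR^m$, because the Zariski closure of such an image is unirational. The unit circle is a regular image of $\IR$, but it is not a polynomial image of a ball, because real polynomials satisfying $p^2+q^2=1$ are constant. Thus the hypothesis on the interior in Theorem \ref{thm:ball} cannot be replaced by rationality of the Zariski closure.
\end{example}

\end{document}
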